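\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{times}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lev}{\mathcal L}
\newcommand{\ECH}{\mathit{ECH}}
\newcommand{\HM}{\widehat{\mathit{HM}}{}}
\newcommand{\fd}{\mathfrak d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{Int}
\renewcommand{\thesubsection}{\Alph{subsection}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Liouville domains of finite ECH capacity}
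\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

In \cite[Theorem 1.2]{Be1}, G.~Beiner established the following fact:

\begin{theorem}[Beiner] \label{t:be}
A connected $4$-dimensional Liouville domain with disconnected boundary has
infinite ECH capacities.
\end{theorem}

The domains in question, discovered by McDuff \cite{Mc1}, were the first
examples of Liouville domains which are not Weinstein; Bowden \cite{Bo} later
studied examples with connected boundary. Deciding which Liouville domains can
be made Weinstein is a basic open problem (see \cite{CE,El2}). In dimension $4$,
positive answers are known when the boundary is the standard sphere \cite{El1},
when it is planar \cite{We}, and when it has a suitable planar spinal open book
\cite{LVW}. In all these cases, the domain is first foliated by holomorphic
curves of genus zero, and the Weinstein structure is read off from the
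foliation.

We solve the problem here for all domains of finite ECH capacity, whatever their
boundary. In other words, the conclusion of Theorem~\ref{t:be} holds for
\emph{every} $4$-dimensional Liouville domain which cannot be made Weinstein:

\begin{theorem}[Weinstein Structures] \label{t:w}
Let $(X,\lambda)$ be a connected $4$-dimensional Liouville domain whose first
ECH capacity is finite. Then:
\begin{itemize}
\item
there is a function $f$, supported in the interior of $X$, such that
$(X,\lambda+df)$ is a Weinstein domain;
\item
there is a complex structure on $X$ making it a Stein domain whose K\"ahler form
is $d\lambda$.
\end{itemize}
\end{theorem}

A companion problem, raised by Eliashberg \cite[Problems 1.4 and 1.5]{El2}, is
whether a Weinstein structure is determined up to homotopy by the underlying
symplectic data. It is open in general (see the discussion in \cite{BRW}), and
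we settle it for the same class of domains:

\begin{theorem}[Uniqueness] \label{t:u}
Let $X$ be as in Theorem~\ref{t:w}. Any two Weinstein structures on $X$ whose
Liouville forms are homotopic to $\lambda$ through Liouville forms are Weinstein
homotopic.
\end{theorem}

Let us explain the words used in these statements. A \emph{Liouville domain} is
a compact manifold $X$ with a $1$-form $\lambda$ such that $\omega:=d\lambda$ is
symplectic and the vector field $Z$ defined by $\omega(Z,\cdot)=\lambda$ exits
transversely through $Y:=\del X$. The kernel $\xi$ of $\lambda$ on $Y$ is then a
contact structure. A \emph{Weinstein structure} consists of such a form and of a
Morse function $\phi$, having $Y$ as a regular level set, which satisfies
$$ d\phi(Z) \ge c\,\bigl(|Z|^2+|d\phi|^2\bigr) \quad\text{for some } c>0. $$
In a Weinstein homotopy, $\phi$ may also go through births and deaths of
critical points.

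Assume now that $Y$ is a connected $3$-manifold. Its embedded contact homology
$\ECH(Y,\xi)$, with coefficients in $\Z/2$, is generated by finite collections
of closed Reeb orbits. It has a distinguished element $[\varnothing]$, the
\emph{contact invariant}, and an endomorphism $U$ of degree $-2$. The
\emph{first ECH capacity} of $X$, due to Hutchings \cite{Hu1}, is the least
action needed to represent a class $\sigma$ with $U\sigma=[\varnothing]$. Thus,
it is finite exactly when
\begin{equation} \label{e:U}
   [\varnothing] \in U\bigl(\ECH(Y,\xi)\bigr),
\end{equation}
a condition which only involves the contact manifold $(Y,\xi)$. The capacity is
also monotone under all symplectic embeddings, exact or not \cite{Hu1}.
Theorem~\ref{t:w} therefore gives:

\begin{corollary}[Fillings and Subdomains] \label{c:f}
Let $(Y,\xi)$ be a closed connected contact $3$-manifold satisfying \eqref{e:U}.
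Every exact filling of $(Y,\xi)$ is Stein, and so is every Liouville domain
which embeds symplectically into such a filling. In particular, all these
domains have handle decompositions without handles of index greater than $2$.
\end{corollary}

For instance, the cotangent disk bundle of any closed non-orientable surface has
finite capacities \cite[Proposition 4.10]{Be1}. So the corollary applies to all
exact fillings of the unit cotangent bundle, and to all Liouville domains lying
in the cotangent bundle.

Theorems \ref{t:w} and \ref{t:u} are derived from a statement about almost
complex structures, which makes no assumption at the boundary. A function $\phi$
is \emph{$J$-convex}%
\footnote{That is, strictly plurisubharmonic. We write $d^J\phi:=-d\phi\circ J$,
and all functions are smooth.}
if $dd^J\phi(v,Jv)>0$ for every non-zero vector $v$.

\begin{theorem}[Convex Functions] \label{t:c}
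Let $(X,\lambda)$ be as in Theorem~\ref{t:w}. For every almost complex structure
$J$ compatible with $d\lambda$, there exists a $J$-convex function on $X$.
\end{theorem}

The proof uses no foliation, and the genus of the holomorphic curves plays no
role in it. If there is no $J$-convex function, then $X$ contains a compact set
$K$ on which the maximum principle holds (Section~\ref{s:pc}). Holomorphic curves
of bounded area either meet $K$ or remain at a definite distance from it
(Section~\ref{s:hc}). As a result, we can build a version of the ECH cobordism
map which only counts the Seiberg--Witten solutions staying away from $K$. This
map takes a non-zero value on the contact invariant. On the other hand, it kills
the image of $U$, because the base point defining $U$ can be moved into $K$
(Section~\ref{s:mo}).

\begin{remark}[About the Hypothesis]
Theorem~\ref{t:w} has no converse: cotangent disk bundles of orientable surfaces
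of genus at least $2$ are Weinstein and have infinite capacities \cite{Be1}.
Also, we only deal with exact symplectic forms, since this is the setting of the
compactness theorem of Hutchings and Taubes \cite{HT} that we use.
\end{remark}

Finally, one may wonder whether the alternative capacities of \cite{Hu3}, which
are defined by holomorphic curves alone, could replace the ECH capacities. They
cannot. The example below shows at the same time that Giroux's theorem
\cite[Theorem 3]{Gi}, by which Donaldson's hypersurfaces can be chosen with
Weinstein complements, does not extend to all \emph{connected} symplectic
surfaces dual to the symplectic class.

\begin{proposition}[A Non-Weinstein Complement] \label{p:ex}
Some bielliptic surface contains a connected symplectic surface of genus $3$,
Poincar\'e dual to a multiple of the K\"ahler class, whose exterior is a
Liouville domain with finite alternative ECH capacities and carries no Weinstein
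structure.
\end{proposition}

\subsection{Convex functions and pseudoconcave sets} \label{s:pc}

On an almost complex manifold $(M,J)$, we set
$$ \Lev\phi(v) := dd^J\phi(v,Jv), \qquad
   |d\phi|_v := \bigl(d\phi(v)^2+d\phi(Jv)^2\bigr)^{1/2}. $$
The quadratic form $\Lev\phi$ is the \emph{Levi form} of $\phi$. It is natural
under holomorphic maps, and it obeys the chain rule
\begin{equation} \label{e:chain}
   \Lev(\chi\circ\phi)(v) = \chi'(\phi)\,\Lev\phi(v) + \chi''(\phi)\,|d\phi|_v^2 .
\end{equation}
In terms of a torsion-free connection $\nabla$, it reads
\begin{equation} \label{e:hess}
   \Lev\phi(v) = \nabla^2\phi(v,v)+\nabla^2\phi(Jv,Jv)+d\phi\bigl(B(v)\bigr),
\end{equation}
where $B(v):=(\nabla_{Jv}J)v-(\nabla_vJ)Jv$. From now on, $M$ has dimension $4$
and no boundary. The \emph{complex kernel} of a non-zero covector is the complex
line contained in its kernel.

\begin{definition}[Pseudoconcave Sets]
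A compact set $K\subset M$ is \emph{obstructed} if no function is $J$-convex on
a neighborhood of $K$. It is \emph{pseudoconcave} if it is non-empty and if, for
every $x\in K$ and every $J$-convex function $\psi$ defined near $x$, the
restriction of $\psi$ to $K$ does not have a local maximum at $x$.
\end{definition}

In complex manifolds, these are the local maximum sets of S\l odkowski
\cite{Sl}, and the next lemma is due to Shcherbina \cite{Sh}. Integrability is
not needed for it.

\begin{lemma}[Existence of Pseudoconcave Sets] \label{l:ex}
Every obstructed compact set contains a pseudoconcave set.
\end{lemma}

\begin{proof}
A neighborhood of the intersection of a chain of compact sets contains one of
them. Hence, the intersection of a chain of obstructed sets is obstructed, and
Zorn's lemma provides a minimal obstructed subset $K$. It is not empty.

Suppose that a $J$-convex function $\psi$ has a local maximum on $K$ at $x$. We
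make this maximum strict by subtracting a small multiple of $\dist(\cdot,x)^2$.
After adding a constant, we have $\psi(x)>0$ and $\psi<0$ on $K\cap\del B$, for
some small ball $B$ around $x$. Let $\chi\colon\R\to\R$ be a convex function
which vanishes on $\R_{\le0}$ and has positive derivative on $\R_{>0}$. The
function equal to $\chi\circ\psi$ in $B$ and to $0$ elsewhere is smooth near
$K$; call it $\beta$. By \eqref{e:chain}, $\Lev\beta$ is non-negative along $K$
and positive definite on the open set $O:=B\cap\{\psi>0\}$.

By minimality, some function $\phi$ on $M$ is $J$-convex near $K-O$. The points
of $K$ where $\Lev\phi$ is not positive definite form a compact subset of $O$.
So, for large $A$, the function $\phi+A\beta$ is $J$-convex near $K$, which is
absurd.
\end{proof}

We will use pseudoconcavity in the following form:

\begin{lemma}[Maximum Principle] \label{l:mp}
Let $K$ be pseudoconcave and let $\psi$ be a function having a local maximum on
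$K$ at $x$, with $d\psi(x)\ne0$. Then $\Lev\psi\le0$ on the complex kernel of
$d\psi(x)$.
\end{lemma}

\begin{proof}
Otherwise, \eqref{e:chain} shows that $e^{A\psi}$ is $J$-convex near $x$ for
large $A$.
\end{proof}

By a \emph{$J$-curve} in an open set $W\subset M$, we mean the image of a proper
$J$-holomorphic map from a Riemann surface to $W$ which is non-constant on every
component. Its singular points are isolated, and the regular part of each
irreducible component is connected \cite{Mc2}.

\begin{lemma}[Subsets of Curves] \label{l:sub}
If a $J$-curve $C$ has no compact irreducible component, no compact subset of
$C$ is obstructed.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:ex}, it suffices to rule out a pseudoconcave set $K\subset C$.
Such a set has no isolated point, so it meets some component $C_0$ of the
regular part of $C$. It cannot contain $C_0$, whose closure is not compact.
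Therefore, we can find a closed coordinate disk in $C_0$ which meets $K$, but
only along its boundary. Take $x\in K$ on that boundary. Minus the square of the
radial coordinate, extended arbitrarily to a neighborhood of $x$ in $M$, is a
function $\psi$ which has a local maximum on $K$ at $x$ and whose differential
does not vanish on $T_xC$. The complex kernel $H$ of $d\psi(x)$ is thus
transverse to $T_xC$.

Now add $A\dist(\cdot,C_0)^2$ to $\psi$. This changes neither $d\psi(x)$ nor the
values of $\psi$ on $K$ near $x$. By \eqref{e:hess}, it makes the Levi form
positive on $H$ when $A$ is large, in contradiction with Lemma~\ref{l:mp}.
\end{proof}

\subsection{Holomorphic curves and pseudoconcave sets} \label{s:hc}

The aim of this section is the following version of the continuity principle of
complex analysis:

\begin{proposition}[Gap Property] \label{p:gap}
Let $W$ be an exact symplectic $4$-manifold without boundary, $J$ a compatible
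almost complex structure and $K\subset W$ a pseudoconcave set. For every $a>0$,
there exists $\eps>0$ such that each $J$-curve in $W$ of area at most $a$ either
meets $K$ or lies at distance greater than $\eps$ from $K$.
\end{proposition}

Distances are measured with a $J$-invariant metric. Following Oka and Takeuchi
\cite{Tk}, we will study minus the logarithm of the distance between $K$ and a
curve. Since we have no control on the curvature or on the singularities of the
curve, we regard this as a function of two points, and we equip $W\times W$ with
the structure $J\oplus J$. Given a function $\Psi$ on $W\times W$ whose two
partial differentials at $(x,y)$ are non-zero, we denote their complex kernels
by $H_x\subset T_xW$ and $H_y\subset T_yW$.

\begin{lemma}[Maximum Principle in Two Variables] \label{l:two}
Let $x\in K$, let $w\colon\D\to W$ be a non-constant $J$-holomorphic disk and
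set $y:=w(0)$. Let $\Psi$ be a function near $(x,y)$ with non-zero partial
differentials. If $G(x',\zeta):=\Psi(x',w(\zeta))$ has a local maximum on
$K\times\D$ at $(x,0)$, then $\Lev\Psi\le0$ on $H_x\oplus H_y$.
\end{lemma}

\begin{proof}
Suppose first that $w$ is an immersion. Since $\del_\zeta G(x,0)=0$, the tangent
line to $w$ at $0$ is $H_y$. By continuity, it is enough to consider vectors
$(v,v')\in H_x\oplus H_y$ with $v\ne0$. Choose a smooth map $\tau$ from a
neighborhood of $x$ to $\D$ such that $\tau(x)=0$, the differential $d\tau(x)$
is complex linear, and $dw(d\tau(v))=v'$. The function
$\psi(x'):=G(x',\tau(x'))$ has a local maximum on $K$ at $x$. Because
$\del_\zeta G(x,0)=0$, we have $d\psi(x)=\del_x\Psi(x,y)$, and the second
derivatives of $\tau$ do not contribute to the Hessian of $\psi$ at $x$. Formula
\eqref{e:hess} and naturality then give
$$ \Lev\psi(v) = \Lev G\bigl(v,d\tau(v)\bigr) = \Lev\Psi(v,v'), $$
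and Lemma~\ref{l:mp} applies.

In general, subtract $\dist(x',x)^4+\dist(y',y)^4$ from $\Psi(x',y')$. The
$2$-jet at $(x,y)$ is unchanged. The maximum becomes strict, since
$w(\zeta)\ne y$ for small $\zeta\ne0$. On a sufficiently small closed disk
around $0$, the map $w$ is a uniform limit of $J$-holomorphic immersions $w_n$
\cite{Mc2,ST}. The functions $\Psi(x',w_n(\zeta))$ have local maxima on
$K\times\D$ at points $(x_n,\zeta_n)$ tending to $(x,0)$. So the inequality
holds at the points $(x_n,w_n(\zeta_n))$, and it passes to the limit.
\end{proof}

In the next estimate, the important feature is that the error grows only
linearly with $d\phi$.

\begin{lemma}[Levi Form of the Distance] \label{l:dist}
There are constants $c,\delta_0>0$ with the following property. Let $x\in K$ and
$y\in W$ be points at distance $\delta\in(0,\delta_0)$, let $\phi$ be a function
near $x$ with $|d\phi(x)|<1/\delta$, and set
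$$ \Psi(x',y') := -\log\dist(x',y')+\phi(x'). $$
Then both partial differentials of $\Psi$ at $(x,y)$ are non-zero and, for each
unit vector $v\in H_x$, there exists $v'\in H_y$ such that
$$ \Lev\Psi(v,v') \ge \Lev\phi(v) - c\,\bigl(1+|d\phi|_v\bigr). $$
\end{lemma}

\begin{proof}
The implied constants below depend only on $K$, $J$ and the metric. Let
$P\colon T_yW\to T_xW$ be the Levi-Civita transport along the geodesic from $y$
to $x$, and let $\nu$ be the unit tangent vector of this geodesic at $x$. We have
$PJ-JP=O(\delta)$. Put $\ell:=-\log\dist$. For a vector $V=(u,u')$ at $(x,y)$
with $|u|,|u'|\le1$, write $k:=u-Pu'$. By the first and second variation
formulas, the function $\frac12\dist^2$ has differential
$\delta\langle\nu,k\rangle$ and Hessian $|k|^2+O(\delta^2)$ on $V$. Hence
\begin{equation} \label{e:ell}
   d\ell(V) = -\frac{\langle\nu,k\rangle}{\delta}, \qquad
   \nabla^2\ell(V,V) = \frac{Q(k)}{\delta^2}+O(1),
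\end{equation}
where $Q(k):=2\langle\nu,k\rangle^2-|k|^2$. In particular, the partial
differentials of $\Psi$ do not vanish, and $H_y$ is the orthogonal complement of
the complex line through $P^{-1}\nu$.

Let $v\in H_x$ be a unit vector and set $m:=|d\phi|_v$. Decompose $v$ as
$v_0+v_1$, with $v_1\in\C\nu$ and $v_0\perp\C\nu$. The condition $v\in H_x$ means
that
$$ \langle\nu,v\rangle=\delta\,d\phi(v) \quad\text{and}\quad
   \langle\nu,Jv\rangle=\delta\,d\phi(Jv), $$
so $|v_1|=\delta m$. Define $v'$ as the orthogonal projection of $P^{-1}v_0$ to
$H_y$. Then $Pv'=v_0+O(\delta)$, whence
$$ v-Pv' = v_1+O(\delta), \qquad Jv-PJv' = Jv_1+O(\delta). $$
Since $v_1\in\C\nu$, we have $Q(v_1)+Q(Jv_1)=0$. By \eqref{e:ell}, the sum of
the two Hessian terms in the expression \eqref{e:hess} for $\Lev\ell(v,v')$ is
therefore $O(1+m)$. As $B$ is a smooth quadratic bundle map,
$$ |B(v)-PB(v')| = O\bigl(|v-Pv'|+\delta\bigr) = O\bigl(\delta(1+m)\bigr), $$
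so the remaining term $d\ell\bigl(B(v),B(v')\bigr)$ is $O(1+m)$ as well.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:gap}]
Suppose that $J$-curves $C_n$ of area at most $a$ are disjoint from $K$ while
$\dist(C_n,K)$ tends to $0$. We apply Taubes' compactness theorem, which
requires no bound on the genus (\cite[\S3]{Ta1}, see also \cite[\S2.4]{Hu2}): on
compact subsets of $W$, a subsequence converges as point sets to a $J$-curve
$C$. The compact set $C\cap K$ is non-empty. By exactness, $C$ has no compact
irreducible component. Lemma~\ref{l:sub} then yields a relatively compact open
neighborhood $O$ of $C\cap K$ and a function $\phi_0\ge0$ such that
$\Lev\phi_0(v)\ge1$ for all unit vectors $v$ over $\overline O$.

Fix $A>c+c^2/4$, where $c$ is given by Lemma~\ref{l:dist}, and set
$\phi:=e^{A\phi_0}$. For each unit vector $v$ over $\overline O$,
\begin{equation} \label{e:pos}
\begin{split}
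   \Lev\phi(v)-c\,\bigl(1+|d\phi|_v\bigr)
   &\ge Ae^{A\phi_0}\bigl(1+A\,|d\phi_0|_v^2-c\,|d\phi_0|_v\bigr)-c \\
   &\ge A-c^2/4-c > 0 .
\end{split}
\end{equation}
Consider $\Psi(x,y):=-\log\dist(x,y)+\phi(x)$ on $(K\cap\overline O)\times C_n$.
Its supremum is finite for each $n$ and tends to infinity with $n$. For large
$n$, it is attained at a point $(x_n,y_n)$, and $\dist(x_n,y_n)$ tends to $0$.
Moreover $x_n\in O$ for large $n$, because the compact set $K\cap\del O$ is
disjoint from $C$. Lemma~\ref{l:two}, applied to a disk in $C_n$ centered at
$y_n$, says that $\Lev\Psi\le0$ on $H_{x_n}\oplus H_{y_n}$. This contradicts
Lemma~\ref{l:dist} and \eqref{e:pos}.
\end{proof}

\subsection{Monopoles and pseudoconcave sets} \label{s:mo}

We now prove Theorem~\ref{t:c}. We rely on the monopole Floer theory of
Kronheimer and Mrowka \cite{KM}, in the form given to it by Hutchings and Taubes
\cite{HT}. The setting is the following:
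\begin{itemize}
\item
$N$ is an exact symplectic cobordism from $Y_+$ (convex end) to $Y_-$ (concave
end), where $Y_\pm$ are connected and carry non-degenerate contact forms;
\item
$\overline N$ is its completion, and $J$ is a compatible almost complex
structure which is cylindrical on the ends and near $\del N$;
\item
the Seiberg--Witten equations on $Y_\pm$, $\R\times Y_\pm$ and $\overline N$ are
perturbed by a large multiple $r$ of the contact or symplectic form, and by
small generic terms ensuring transversality \cite[\S\S2.2 and 4.2]{HT};
\item
the solutions on the $4$-manifolds are called \emph{instantons}; their spinors
have two components $(\alpha,\beta)$, where $\alpha$ is a section of a Hermitian
line bundle, and $|\alpha|$ is gauge invariant;
\item
$L_0$ is a positive number smaller than all periods of closed Reeb orbits on
$Y_\pm$, and $\ECH^L$ is the homology of the subcomplex spanned by the
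collections of orbits of total action less than $L$.
\end{itemize}
Here are the results we need. The real numbers $L$ are always chosen outside the
discrete set of total actions.

\begin{theorem}[Hutchings--Taubes, Taubes] \label{t:ht}
Fix $L\ge L_0$, a compact set $Q\subset\Int N$ and a small number $\delta>0$. If
$r$ is large enough, and if the generic terms are small enough for this $r$, the
following assertions hold.
\begin{itemize}
\item[(a)]
The solutions on $Y_\pm$ of energy less than $2\pi L$ are irreducible and span a
finite-dimensional subcomplex $C_L(Y_\pm)$ of the complex defining
$\HM^*(Y_\pm)$. Its homology is isomorphic to $\ECH^L(Y_\pm)$, compatibly with
increasing $L$ and with Taubes' isomorphism $\HM^{-*}\simeq\ECH_*$. The complex
$C_{L_0}(Y_\pm)$ has a single generator $e_\pm$, which represents
$[\varnothing]$.
\item[(b)]
If an instanton on $\overline N$ or $\R\times Y_\pm$ has index at most $2$ and
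its limit at $+\infty$ has energy less than $2\pi L$, then so does its limit at
$-\infty$. The count of instantons of index $0$ on $\overline N$ is a chain map
$\Phi\colon C_L(Y_+)\to C_L(Y_-)$, and $\Phi(e_+)=e_-$.
\item[(c)]
For every instanton on $\overline N$ as in \textup{(b)}, there is a $J$-curve
$C$ in $\Int N$, possibly empty and of area at most $L$, such that:
\begin{itemize}
\item each point of $Q$ where $|\alpha|\le3/4$ is within $\delta$ of $C$;
\item each point of $C\cap Q$ is within $\delta$ of a point where
$|\alpha|\le1/4$.
\end{itemize}
If the limit at $+\infty$ is $e_+$, then $C$ is empty.
\item[(d)]
For a generic point $y\in Y_+$, the count of instantons of index $2$ on
$\R\times Y_+$ with $\alpha(0,y)=0$ is a chain map $U_y$ of $C_L(Y_+)$. It is the
restriction of a chain map inducing on $\HM^*(Y_+)$ the endomorphism which
corresponds to $U$.
\end{itemize}
\end{theorem}

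Assertion (a) is the content of \cite[\S\S2--3]{HT}. Assertion (b) is
Proposition 5.2, Corollary 5.3 and Remark 1.11 there, and (d) follows from (b)
and \cite[Theorem 1.1]{Ta2}. In (c), the curve $C$ is the part lying in $\Int N$
of the broken curve given by \cite[Proposition 7.1]{HT}. Its area is bounded by
Stokes' theorem, which also shows that it is empty when there is no positive
end. That proposition is stated without the abstract perturbations of \cite{KM}.
The inequalities in (c) survive small such perturbations because, for fixed $r$,
perturbed instantons converge to broken unperturbed ones, as in the proof of
\cite[Proposition 5.2]{HT}.

\begin{proof}[Proof of Theorem~\ref{t:c}]
By Theorem~\ref{t:be}, the boundary of $X$ is connected, and it satisfies
\eqref{e:U}. Enlarge $X$ by a piece of the symplectization so that the contact
form on the new boundary $Y_+$ is non-degenerate, and extend $J$. If the theorem
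fails, the original domain is obstructed, so it contains a pseudoconcave set $K$
(Lemma~\ref{l:ex}).

Remove from the added collar a small irrational ellipsoid, with boundary $Y_-$.
What remains is an exact cobordism $N$ from $Y_+$ to $Y_-$ containing $K$ in its
interior. We make $J$ cylindrical near $\del N$ without changing it near $K$.
The ECH differential of an irrational ellipsoid vanishes \cite{Hu1}. Thus, by
(a), the cycle $e_-$ is not a boundary in any of the complexes $C_L(Y_-)$.

\medskip\noindent\emph{Step 1: choice of the constants.}
Pick $\sigma\in\ECH(Y_+)$ with $U\sigma=[\varnothing]$, and $L_1>L_0$ such that
$\sigma$ comes from $\ECH^{L_1}(Y_+)$. This last group being finite, there is an
$L>L_1$ such that all its elements which vanish in $\ECH(Y_+)$ already vanish in
$\ECH^L(Y_+)$. Next, by Proposition~\ref{p:gap}, there is a $\delta>0$ such that
every $J$-curve in $\Int N$ of area at most $L$ either meets $K$ or lies at
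distance greater than $2\delta$ from it. We take $\delta$ so small that the
closed $\delta$-neighborhood $Q$ of $K$ is contained in $\Int N$. Finally, we fix
$r$ and the perturbations so that Theorem~\ref{t:ht} holds for $L_0$, $L_1$ and
$L$.

Represent $\sigma$ by a cycle $\eta\in C_{L_1}(Y_+)$. By (d), the cycle
$U_y\eta+e_+$ lies in $C_{L_1}(Y_+)$ and vanishes in $\HM^*(Y_+)$. The choice of
$L$ then gives
\begin{equation} \label{e:eta}
   U_y\eta = e_+ + \del\zeta \quad\text{for some } \zeta\in C_L(Y_+).
\end{equation}

\medskip\noindent\emph{Step 2: instantons avoiding $K$.}
Let $\fd$ be an instanton on $\overline N$ of index at most $2$ whose limit at
$+\infty$ is a generator of $C_L(Y_+)$. Set
$$ m(\fd) := \min\nolimits_Q |\alpha| $$
and let $C$ be the curve provided by (c). If $C$ meets $K$, then
$m(\fd)\le1/4$. If not, $C$ is at distance greater than $\delta$ from $Q$, and so
$m(\fd)>3/4$. In the second case, we say that $\fd$ \emph{avoids $K$}.

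The moduli spaces of these instantons are compactified by broken instantons.
These have one piece on $\overline N$ and possibly other pieces on the cylinders
$\R\times Y_\pm$; by (b), all the intermediate limits are generators of
$C_L(Y_\pm)$. We say that a broken instanton avoids $K$ if its piece on
$\overline N$ does. Convergence in the compactified spaces implies uniform
convergence of $|\alpha|$ on $Q$. Hence $m$ is continuous on them, and it omits
the interval $(1/4,3/4]$. We conclude:
\begin{quote}
$(*)$\quad \emph{In each compactified moduli space, the elements which avoid $K$
form an open and closed subset.}
\end{quote}

Define $\Phi_K\colon C_L(Y_+)\to C_L(Y_-)$ by counting the instantons of index
$0$ which avoid $K$. The relation $\del\Phi=\Phi\del$ is proved by counting the
ends of the moduli spaces of dimension $1$. By $(*)$, we may keep only the
components which avoid $K$, and this gives $\del\Phi_K=\Phi_K\del$. Furthermore,
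by the last sentence of (c), all instantons with limit $e_+$ avoid $K$, so
\begin{equation} \label{e:one}
   \Phi_K(e_+) = \Phi(e_+) = e_- .
\end{equation}

\medskip\noindent\emph{Step 3: moving the base point.}
Let $\gamma\colon[0,\infty)\to\overline N$ be a path which starts at a point
$p\in K$ and eventually runs up the ray $[0,\infty)\times\{y\}$ in the positive
end. We recall why $\Phi$ is compatible with $U$ \cite[\S\S25--26]{KM}. Let $H$
count the pairs $(\fd,t)$ where $\fd$ is an instanton of index $1$ on
$\overline N$ and $\alpha(\gamma(t))=0$.%
\footnote{Counting zeros has its usual meaning here. The value $\alpha(q)$ at a
point $q$ is a section of the line bundle, over the moduli space, whose Euler
class defines $U$. One either perturbs this section slightly to make it
transverse or, as in \cite[\S\S21 and 25]{KM}, evaluates a cocycle representing
the Euler class, which can be chosen with support in $\{|\alpha(q)|<1/4\}$.}
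The analogous pairs with $\fd$ of index $2$ form a space of dimension $1$, whose
ends are of three kinds:
\begin{itemize}
\item
$t=0$; these are the instantons of index $2$ with $\alpha(p)=0$, and their count
defines a map $\Phi^p$;
\item
$t\to\infty$; an instanton of index $2$ carrying the zero splits off along
$\R\times Y_+$ and leaves one of index $0$ on $\overline N$, which contributes
$\Phi U_y$;
\item
$t$ stays bounded and an instanton of index $1$ splits off along one of the two
cylinders, which contributes $H\del+\del H$.
\end{itemize}
Therefore $\Phi^p+\Phi U_y=H\del+\del H$.

Now keep only the pairs for which $\fd$ avoids $K$. By $(*)$, they form a union
of components, and an end belongs to one of these components exactly when its
piece on $\overline N$ avoids $K$. There is no longer any end of the first kind,
since $|\alpha(p)|>3/4$. Denoting by $H_K$ the part of $H$ which counts
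instantons avoiding $K$, we obtain
\begin{equation} \label{e:zero}
   \Phi_K U_y = H_K\del+\del H_K .
\end{equation}
Applying \eqref{e:zero} to the cycle $\eta$, and using \eqref{e:eta} and
\eqref{e:one}, we get
$$ e_- = \del\,\bigl(H_K\eta+\Phi_K\zeta\bigr) \quad\text{in } C_L(Y_-). $$
But $e_-$ is not a boundary. This contradiction proves the theorem.
\end{proof}

\subsection{Convex functions and Weinstein domains} \label{s:we}

It remains to pass from Theorem~\ref{t:c} to Theorems \ref{t:w} and \ref{t:u}.
We call a function on $X$ \emph{defining} if it is negative in the interior and
has $\del X$ as a regular zero level.

\begin{lemma}[Convex Defining Functions] \label{l:def}
Let $J$ be an almost complex structure on $X$.
\begin{itemize}
\item
Assume that $X$ has a $J$-convex function, and let $\rho$ be a defining function
which is $J$-convex near $\del X$. Then there is a $J$-convex defining function
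equal to $\rho$ near $\del X$.
\item
If $\phi$ is a $J$-convex defining function, then $d^J\phi$ is a Liouville form
whose Liouville field $Z$ satisfies $d\phi(Z)\ge c\,(|Z|^2+|d\phi|^2)$ for some
$c>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\phi_0$ be $J$-convex on $X$, and let $\{-2\eps\le\rho\le0\}$ be a collar
on which $\rho$ is $J$-convex. For small $\eps'>0$, the function
$-\eps+\eps'\phi_0$ is less than $\rho$ along $\del X$ and greater than $\rho$
along the inner boundary of the collar. Take a regularized maximum of the two
functions on the collar, and extend it inwards by $-\eps+\eps'\phi_0$. The result
is $J$-convex by the chain rule, since a regularized maximum is convex and
non-decreasing in each variable, with partial derivatives of sum $1$.

For the second point, $dd^J\phi$ tames $J$, so it is symplectic, and
$$ d\phi(Z) = d^J\phi(JZ) = dd^J\phi(Z,JZ). $$
The right-hand side is comparable to $|Z|^2$, and $|Z|$ is comparable to
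$|d\phi|$. In particular, $Z$ exits transversely through $\del X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:w}]
The Liouville flow provides a collar $(-\eps,0]\times Y$ on which
$\lambda=e^s\lambda_Y$, where $\lambda_Y$ is the induced contact form. Choose a
compatible $J$ which, on this collar, preserves $\xi$ and maps $\del_s$ to the
Reeb field. Then $\lambda=d^J(e^s-1)$ near $\del X$. By Theorem~\ref{t:c} and
Lemma~\ref{l:def}, there is a $J$-convex defining function $\phi$ equal to
$e^s-1$ near $\del X$. After a small perturbation, $\phi$ is Morse. So
$\lambda':=d^J\phi$ is a Weinstein form which coincides with $\lambda$ near
$\del X$.

The forms $\lambda_t:=(1-t)\lambda+t\lambda'$ have differentials which tame $J$
and are therefore symplectic. Moser's argument gives an isotopy $h_t$, supported
in the interior, such that $h_t^*\lambda_t=\lambda+df_t$ with $f_t$ also
supported in the interior. This proves the first assertion, with $f:=f_1$. The
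second one follows from a result of Giroux \cite[Corollary 19]{Gi}, based on
\cite[Theorem 13.5]{CE}: on any Weinstein domain, the symplectic form is equal to
$dd^I\psi$ for some complex structure $I$ and some $I$-convex defining function
$\psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:u}]
By \cite[Theorem 13.5]{CE}, we may assume after Weinstein homotopies that the two
structures are $(d^{J_i}\phi_i,\phi_i)$, $i\in\{0,1\}$, where $J_i$ is integrable
and $\phi_i$ is a $J_i$-convex defining function. Let $\lambda_t$ be a path of
Liouville forms between them. By Gray's theorem, all the contact structures
$\xi_t$ induced on $\del X$ satisfy \eqref{e:U}.

Join $J_0$ to $J_1$ by almost complex structures $J_t$ which are compatible with
$d\lambda_t$ and preserve $\xi_t$. For any defining function $\rho$, the form
$d^{J_t}\rho$ restricts on $\del X$ to a positive multiple of $\lambda_t$. Hence
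the Levi form of $\rho$ is positive on $\xi_t$, and $e^{A\rho}-1$ is $J_t$-convex
near $\del X$ for large $A$. Theorem~\ref{t:c} and Lemma~\ref{l:def} thus give,
for each $t$, a $J_t$-convex defining function. Such a function remains suitable
for nearby values of $t$, and those which suit a given $t$ form a convex set.
With a partition of unity on $[0,1]$, we get a smooth path of $J_t$-convex
defining functions $\phi_t$ from $\phi_0$ to $\phi_1$. If this path is generic,
$(d^{J_t}\phi_t,\phi_t)$ is a Weinstein homotopy by Lemma~\ref{l:def}.
\end{proof}

We end with the example announced in the introduction. It is an equivariant form
of Auroux's disconnected symplectic surfaces in the $4$-torus, as presented in
\cite[Proposition 10]{Gi}.

\begin{proof}[Proof of Proposition~\ref{p:ex}]
On $T:=\R^4/\Z^4$, with the form $\omega:=dx_1\wedge dx_2+dx_3\wedge dx_4$,
consider the free symplectic involution
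$$ \iota(x_1,x_2,x_3,x_4) := (x_1+\tfrac12,\,x_2,\,-x_3,\,-x_4). $$
The quotient $V:=T/\iota$ is a bielliptic surface, and $b_2^+(V)=1$. The
symplectic tori
$$ T_1 := \{x_1=0,\ x_2-x_3=0\}, \qquad
   T_2 := \{x_2+x_3=\tfrac12,\ x_4=\tfrac14\} $$
intersect transversely and positively at two points. Both of them are disjoint
from both of their images
$$ \iota T_1 = \{x_1=\tfrac12,\ x_2+x_3=0\}, \qquad
   \iota T_2 = \{x_2-x_3=\tfrac12,\ x_4=-\tfrac14\}. $$
Smoothing the two double points of $T_1\cup T_2$, we obtain a connected
symplectic surface $S$ of genus $3$ which is disjoint from $\iota S$. Its
Poincar\'e dual is
$$ dx_1\wedge(dx_2-dx_3)+(dx_2+dx_3)\wedge dx_4 = \omega+\theta, $$
where $\theta:=dx_2\wedge dx_4-dx_1\wedge dx_3$ satisfies
$\iota^*\theta=-\theta$. So $S\cup\iota S$ is dual to $2[\omega]$, and $S$
projects to a connected embedded symplectic surface in $V$ which is dual, over
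$\R$, to twice the K\"ahler class.

By \cite[Proposition 6]{Gi}, the complement $F$ of a suitable tubular
neighborhood of this surface is a Liouville domain. It has finite alternative
capacities, like every smooth compact domain in a closed symplectic $4$-manifold
with $b_2^+=1$ \cite{Be2}. However, its preimage in $T$ is a connected double
cover with two boundary components, and so has non-zero homology in degree $3$.
Thus $F$ is not homotopy equivalent to a $2$-dimensional complex, and it carries
no Weinstein structure.
\end{proof}

\end{document}
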